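# Area-minimizing cones of arbitrary topology, and arbitrarily slow convergence to tangent cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed orientable manifold $M$ and every $p\equiv 3\pmod 4$, the product of $M$ with sufficiently many $p$-spheres is the link of an area-minimizing cone in Euclidean space. In particular, every finitely presented group is the fundamental group of such a link. The same construction gives area-minimizing currents in Euclidean space that converge to a regular tangent cone at the exact rate $|\log r|^{-1/(2k-2)}$, for every $k\ge2$.

## 1. Introduction

A cone $C(L)$ is *regular* if its link $L$ is a smooth closed embedded submanifold of the unit sphere. It is *area-minimizing* if $L$ is oriented and $C(L)\cap B_1$ has least mass among integral currents with boundary $L$. These cones are the basic models for isolated singularities in the Plateau problem. We ask what their topology can be, and how fast a minimizer must approach one.

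### Previous results

The classical examples come from symmetry, isoparametric theory and calibrated geometry [BDG, FK, HaL, La, TZ]. Using Lawlor's criterion [La], Zhang [Z1] proved that every closed embedded *minimal* submanifold of a sphere spans a minimizing cone after taking its minimal product with enough copies of itself, or with spheres of large total dimension. This leaves the problem of finding minimal submanifolds with prescribed topology.

Zhang [Z2] later obtained minimal submanifolds from closed self-shrinkers that are nondegenerate modulo rotations. In codimension one, Cui [Cu] found minimizing cones with spherical links, and Zhang [Z3] found several new families, including links $\Sigma_h\times S^d$ with $\Sigma_h$ a surface of large odd genus. Each of these constructions starts from a known solution of a geometric equation.

Kapovich and Kollár [KK] showed that every finitely presented group is the fundamental group of the link of an isolated complex singularity. That result does not extend to regular complex cones, because their links, in dimension at least three, have even first Betti number.

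As to rates, Simon [Si] proved that a regular tangent cone of multiplicity one is unique. The rate of convergence is $O(|\log r|^{-\alpha})$ for some $\alpha>0$ depending on the cone; see also [ESV]. For integrable cones the rate is a power of $r$ [AA]. Adams and Simon [AS] constructed minimal submanifolds with logarithmic convergence, starting from a nonintegrable cone that satisfies a sign condition.

### New results

**Theorem A.** *Let $(M,g)$ be any closed Riemannian manifold of positive dimension, let $\mathcal U$ be a $C^\infty$ neighbourhood of $g$, and let $p\equiv3\pmod4$. For all sufficiently large $\ell$ there is a minimal embedding of $M\times(S^p)^\ell$ into a round sphere with the following properties.*

1. *The slices $M\times\{\xi\}$ all carry the same metric, a constant multiple of a metric in $\mathcal U$.*
2. *If $M$ is orientable, the cone over the image is area-minimizing.*

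**Corollary.** *For every finite connected complex $K$ and every $r$, there are a regular area-minimizing cone $C(L)$ and a map $L\to K$ inducing isomorphisms on $\pi_i$ for $i\le r$. In particular, every finitely presented group is the fundamental group of the link of a regular area-minimizing cone.*

*Proof.* Embed a simplicial model of $K$ in a Euclidean space with codimension at least $r+2$. Let $M$ be the boundary of a smooth regular neighbourhood. It is orientable, and by general position $M\to K$ induces isomorphisms on $\pi_i$ for $i\le r$. Apply Theorem A with $p>r$. ∎

**Theorem B.** *For every integer $k\ge2$ there is an area-minimizing integral current $\Sigma$ in a Euclidean ball, smooth and embedded away from $0$, whose tangent cone $C(L)$ at $0$ is regular and has multiplicity one, such that*
$$\operatorname{dist}_{\mathcal H}\big(r^{-1}(\Sigma\cap\partial B_r),\,L\big)\asymp|\log r|^{-1/(2k-2)}\qquad(r\to0).$$

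Thus the exponent in Simon's theorem has no universal positive lower bound, even for minimizers in flat space. To my knowledge both theorems are new, and Theorem A and its corollary are new even as statements about minimal submanifolds of spheres. The dimensions and codimensions are large and are not estimated. I make no claim about hypercones, or about $M$ without the sphere factors.

### Method

We encode $M$ by a system of special quadrics (§3). We then build a family of embedded products of spheres whose volume is maximal where these quadrics vanish (§§2, 4). Round spheres only give quadrics that are linear in the squares of the coordinates. The key point is that Berger metrics on $S^p$ give non-commuting quadratic forms, and these suffice to perform multiplication. A singular perturbation argument (§5) produces an exact minimal submanifold, and a calibration (§6) finishes the proof.

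Several ingredients have precedents. The reduction to weighted area follows Hsiang–Lawson [HsL] and [Z2]. Diagonal quadrics were used for Lagrangian constructions in [MP]. The encoding is in the spirit of the universality theorems of Kempe, Mnëv and Kapovich–Millson [KM]. The treatment of resonance in §5 follows the strategy of [MM, MMP]. Section 6 adapts [La, Z1].

Throughout, $p\equiv3\pmod4$ is fixed and $S(E)$ denotes the unit sphere of $E$. A submanifold is *$W$-minimal* if it is critical for $\int e^W\,d\mathrm{vol}$. For a point, this means a critical point of $W$.

## 2. Warped products

Let $F$ be a closed Riemannian manifold with an orthogonal splitting $TF=\bigoplus T_\alpha$. Let $n_\alpha$ be the rank of $T_\alpha$ and $h_\alpha$ the metric on it. Put $\Delta_\alpha u=\operatorname{div}((\nabla u)^{T_\alpha})$.

A *block* on $F$ is a smooth map $\Phi:F\to\operatorname{Hom}(E,V)$, with $E,V$ Euclidean spaces, such that
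$$\Phi^T\Phi=I,\qquad \Phi^Td\Phi=0,\qquad |d\Phi\,x|^2=\sum_\alpha\langle G_\alpha x,x\rangle h_\alpha,\qquad \Delta_\alpha\Phi=-n_\alpha\Phi G_\alpha \tag{2.1}$$
for some constant symmetric operators $G_\alpha\ge0$ on $E$. We call $E$ the *source* and the $G_\alpha$ the *coefficients*. Set
$$W(x)=\tfrac12\sum_\alpha n_\alpha\log\langle G_\alpha x,x\rangle,\qquad \Psi(x,\xi)=\Phi(\xi)x .$$

**Lemma 2.1.** *Let $X\subset E$ be a submanifold on which all $\langle G_\alpha x,x\rangle$ are positive. Then $\Psi$ immerses $X\times F$, with induced metric*
$$g_X+\sum_\alpha\langle G_\alpha x,x\rangle h_\alpha. \tag{2.2}$$
*If $X$ is $W$-minimal in $E$, the immersion is minimal in $V$. If $X\subset S(E)$ is $W$-minimal in $S(E)$, the immersion is minimal in $S(V)$.*

*Proof.* The first three identities in (2.1) give (2.2). The Laplacian of this metric is
$$\Delta_X+\nabla^XW\cdot\nabla^X+\sum_\alpha\langle G_\alpha x,x\rangle^{-1}\Delta_\alpha.$$
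Since $\nabla^EW=\sum n_\alpha G_\alpha x/\langle G_\alpha x,x\rangle$, we get
$$\Delta\Psi=\Phi\big(H_X-(\nabla^EW)^\perp\big),$$
where $H_X$ is the mean curvature vector in $E$. In the first case this vanishes. In the second it equals $-(\dim X+\dim F)\Psi$, because the radial derivative of $W$ on $S(E)$ is $\dim F$. ∎

The following three operations preserve (2.1), as one checks directly.

* **Direct sum** of blocks on the same $F$. The coefficients are $G_\alpha\oplus G'_\alpha$.
* **Tensor product** of blocks on $F$ and $F'$. This is a block on $F\times F'$ with coefficients $G_\alpha\otimes I$ and $I\otimes G'_{\alpha'}$. The cross terms vanish because $\Phi^Td\Phi=0$.
* **The $t$-fold average** $x\mapsto t^{-1/2}(\Phi(\xi_1)x,\dots,\Phi(\xi_t)x)$. This is a block on $F^t$, split into the bundles $T_\alpha^{\oplus t}$, with coefficients $G_\alpha/t$. It replaces $W$ by $tW+\text{const}$.

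### Round blocks

On $(S^p)^t$, with the trivial splitting, define for $1\le j\le t$
$$\phi_j(\xi)=t^{-1/2}\big(\xi_{r+1}\otimes\cdots\otimes\xi_{r+j}\big)_{r\in\mathbb Z/t}.$$
This unit vector induces $j/t$ times the product metric, and $\Delta\phi_j=-jp\,\phi_j$. So it is a block with source $\mathbb R$ and coefficient $j/t$.

### Berger blocks

Regard $S^p$ as the set of unit column vectors in $\mathbb H^{(p+1)/4}$, and let $e_1,e_2,e_3$ be the imaginary units. Let $T_k$ be spanned by the Killing field $X_k=\xi e_k$, for $k=1,2,3$. Let $T_0=\{v:\xi^*v=0\}$, which has rank $p-3$. Then $\Delta_k=X_k^2$.

Give quaternionic matrices the inner product $\operatorname{Re}\operatorname{tr}(AB^*)$. Taking tensor products over $\mathbb R$, put
$$\psi_j=\xi e_j\xi^*,\qquad \Pi=\{a\in\mathbb R^3:a_1+a_2+a_3=0\},\qquad \Theta(\xi)a=\sum_{j=1}^3a_j\,\psi_j\otimes\psi_j .$$

**Lemma 2.2.** *The following are blocks on $S^p$. In the last row $\{i,j,k\}=\{1,2,3\}$.*

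| block | variable | form of $G_0$ | form of $G_k$, $k=1,2,3$ |
|---|---|---|---|
| $1$ | $u\in\mathbb R$ | $0$ | $0$ |
| $\xi$ | $u\in\mathbb R$ | $u^2$ | $u^2$ |
| $\psi_j$ | $u\in\mathbb R$ | $2u^2$ | $4(1-\delta_{jk})u^2$ |
| $\Theta$ | $a\in\Pi$ | $4\lvert a\rvert^2$ | $8(a_i-a_j)^2$ |

*Proof.* The first two rows are immediate. The $\psi_j$ are orthonormal, and for cyclic $(k,i,j)$,
$$X_k\psi_k=0,\qquad X_k\psi_i=2\psi_j,\qquad X_k\psi_j=-2\psi_i .$$
For $v\in T_0$ we have $d\psi_j(v)=\vartheta(ve_j)$, where $\vartheta(v)=v\xi^*-\xi v^*$. The matrix $\vartheta(v)$ is orthogonal to every $\psi_i$ and has squared norm $2|v|^2$.

The entries of $\psi_j$ are harmonic quadratic polynomials. For the diagonal entries this follows from $e_j+\sum_ke_ke_j\bar e_k=0$. Hence $\Delta\psi_j=-2(p+1)\psi_j$, and so $\Delta_0\psi_j=-2(p-3)\psi_j$. This proves the third row.

For the last row, the same formulas give
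$$X_k\Theta a=2(a_i-a_j)(\psi_i\otimes\psi_j+\psi_j\otimes\psi_i),$$
$$d\Theta(v)a=\sum_ja_j\big(\vartheta(ve_j)\otimes\psi_j+\psi_j\otimes\vartheta(ve_j)\big).$$
These four vectors are orthogonal to each other and to all $\psi_j\otimes\psi_j$. Their squared norms are $8(a_i-a_j)^2$ and $4|a|^2|v|^2$. Next,
$$X_k^2\Theta a=-8(a_i-a_j)(\psi_i\otimes\psi_i-\psi_j\otimes\psi_j)=-\Theta G_ka .$$
Finally, summing over an orthonormal basis of $T_0$,
$$\Delta_0(\psi_j\otimes\psi_j)=-4(p-3)\,\psi_j\otimes\psi_j+2\sum_v\vartheta(ve_j)\otimes\vartheta(ve_j).$$
The last sum is independent of $j$, because $v\mapsto ve_j$ is an isometry of $T_0$. It therefore cancels in $\Delta_0\Theta a$, since $\sum a_j=0$. ∎

## 3. Encoding a manifold by quadrics

A *cell* is a copy of $\Pi\oplus\mathbb R^4$, regarded as a sum of one plane and four lines, with variables $a,u_0,u_1,u_2,u_3$. On $\Pi$ we use the linear coordinates $v=a_3$ and $w=a_1-a_2$.

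Let $Y=\bigoplus_{i\in I}Y_i$ be an orthogonal sum of $N$ cells and some further lines, so that each $Y_i$ is a line or a plane. Let $Y^+$ be the open set where all line coordinates and all the coordinates $v$ are positive. Call a function *diagonal* if it has the form $c+\sum c_i|y_i|^2$.

On each cell define
$$Q_0=3|a|^2+u_1^2+u_2^2+u_3^2-u_0^2,$$
$$Q_k=8(a_i-a_j)^2-|a|^2+3u_i^2+3u_j^2-u_k^2-u_0^2\qquad(\{i,j,k\}=\{1,2,3\}).$$
These are the coefficient forms of $\Theta\oplus1\oplus\psi_1\oplus\psi_2\oplus\psi_3$, minus the squared norm. The functions $Q_0$, $Q_1+Q_2+Q_3$ and $Q_3-8w^2$ are diagonal.

The *cell equations* are
$$Q_j-b_j=0\quad(j=0,1,2,3),\qquad (b_0,b_1,b_2,b_3)=(2,4,4,4).$$
In the last cell we allow $b_3=4-\mu$, with $\mu\ge0$ small. Only §8 uses $\mu>0$.

A *system* consists of all the cell equations and a finite list of diagonal equations. We require that the list contain a copy of $Q_0-b_0=0$ for each cell, and that its length be at most $|I|-N-8$.

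The $4\times4$ matrix of coefficients of $u_0^2,\dots,u_3^2$ in $Q_0,\dots,Q_3$ is invertible. Indeed, let $(c_0,\dots,c_3)$ be in its kernel and put $s=c_1+c_2+c_3$. Then $c_0=s$ and $c_k=s/2$ for $k=1,2,3$, which forces $s=0$. So an invertible linear change turns the cell equations into
$$u_j^2=1+\mu\,\rho_j+R_j(a)\qquad(j=0,1,2,3), \tag{3.1}$$
with rational constants $\rho_j$ and quadratic forms $R_j$.

The $R_j$ have the same span as the $Q_j|_\Pi$, namely the space of all quadratic forms on $\Pi$. Hence **for every quadratic form $R$ on $\Pi$ there is a diagonal function $[R]$ that differs from $R(a)$ by a linear combination of the four functions $Q_j-b_j$.** We can take its coefficients to be rational when $R$ and $\mu$ are rational. Only its constant term depends on $\mu$.

**Proposition 3.1.** *Given $(M,g)$ and $\mathcal U$, there are a system with $\mu=0$ and an embedding $M\subset Y^+$ whose induced metric lies in the interior of $\mathcal U$, such that all equations of the system hold on $M$ and their differentials have common kernel $TM$.*

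*Proof.* We may assume $\mathcal U$ is open. By the Nash–Tognoli theorem [BCR, Ch. 14], we may take $M$ to be a nonsingular real algebraic subset of $\mathbb R^r$. So there are polynomials $P_1(z),\dots,P_e(z)$ vanishing on $M$ with $\bigcap\ker dP_i=TM$.

By Nash's embedding theorem [Na] and a translation, $g=\sum_{j=1}^Jd\iota_j^2$ for some positive functions $\iota_j$. Approximate the $\iota_j^2$ by polynomials $U_j$, so closely that $U_j>0$ on $M$ and $\sum(d\sqrt{U_j})^2\in\mathcal U$.

Products are linear combinations of squares. We can therefore choose polynomials $\lambda_1,\dots,\lambda_N$ such that, with
$$\mathcal V_c=\operatorname{span}(1,z_1,\dots,z_r,\lambda_1^2,\dots,\lambda_c^2),$$
we have $\lambda_c\in\mathcal V_{c-1}$, and all $P_i$ and $U_j$ lie in $\mathcal V_N$. By inserting zero polynomials, arrange that $N\ge e+8$.

Let $Y$ consist of $N$ cells and further lines with coordinates $s_1,\dots,s_r,o_1,\dots,o_J$. Let $\delta>0$ be small. For $P\in\mathcal V_c$, fix an expression of $P$ in the spanning set above. Define a diagonal function $\widehat P$ by the substitutions
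$$z_i\mapsto(s_i^2-1)/\delta,\qquad \lambda_{c'}^2\mapsto[w_{c'}^2]/\delta^2 .$$
Besides the copies of $Q_0-b_0=0$, take the diagonal equations
$$[v_c^2]=\delta^2,\qquad[v_cw_c]=\delta^2\widehat\lambda_c,\qquad o_j^2=\widehat U_j,\qquad\widehat P_i=0. \tag{3.2}$$
The list has length $3N+J+e$, while $|I|-N=4N+J+r$. So this is a system.

Omit the equations $\widehat P_i=0$ for a moment. The others are linearly equivalent to the triangular system
$$v_c^2=\delta^2,\qquad v_cw_c=\delta^2\widehat\lambda_c,\qquad\text{(3.1) for cell }c\qquad(c=1,\dots,N),$$
followed by $o_j^2=\widehat U_j$. On $Y^+$ its Jacobian in the variables other than $s$ is invertible. For $z$ near $M$, its solution is
$$s_i=\sqrt{1+\delta z_i},\quad v_c=\delta,\quad w_c=\delta\lambda_c(z),\quad u_{j,c}=\sqrt{1+R_j(a_c)},\quad o_j=\sqrt{U_j(z)}. \tag{3.3}$$
On this graph $\widehat P_i=P_i(z)$. So (3.3) embeds $M$, and the common kernel of the differentials is $TM$. As $\delta\to0$, the induced metric tends smoothly to $\sum(d\sqrt{U_j})^2$. ∎

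## 4. Realizing a system as a weight

### The target weight

Fix a system and write its equations as $q_\alpha=0$. Give the four equations of each cell the multiplicities $m_\alpha=p-3,1,1,1$. Give each equation in the diagonal list the multiplicity $m_\alpha=p$. Multiply the equations in that list by a small positive rational, so that the sum over the list of $\max_i|c_i|$ is at most $1/2$.

For small $\varepsilon\ge0$, put $q^\varepsilon_\alpha=q_\alpha/(1+\varepsilon b_\alpha)$ for the cell equations, and $q_\alpha^\varepsilon=q_\alpha$ for the diagonal list. Then
$$\sum m_\alpha q_\alpha^\varepsilon=D^\varepsilon+\gamma\,w_N^2,\qquad \gamma=\frac8{1+\varepsilon(4-\mu)}-\frac8{1+4\varepsilon},$$
where $D^\varepsilon$ is diagonal. Append eight more indices to the diagonal list, each with $q^\varepsilon_\alpha=-D^\varepsilon/(8p)$ and $m_\alpha=p$. The sum over all indices is now $\gamma w_N^2$. Therefore
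$$W_\varepsilon:=\tfrac12\sum m_\alpha\log(1+\varepsilon q^\varepsilon_\alpha)
=\tfrac12\sum m_\alpha\big(\log(1+\varepsilon q_\alpha^\varepsilon)-\varepsilon q_\alpha^\varepsilon\big)+\tfrac12\varepsilon\gamma\,w_N^2. \tag{4.1}$$

On a cell,
$$(p-3)Q_0+Q_1+Q_2+Q_3=(3p+12)|a|^2+(p+2)(u_1^2+u_2^2+u_3^2)-pu_0^2 .$$
So the quadratic coefficients of $D^0$ are at most $7p+p/2$ in absolute value. Hence each function $q^\varepsilon_\beta=c+\sum c_i|y_i|^2$ in the enlarged diagonal list has $|c_i|\le15/16+O(\varepsilon)$. For small $\varepsilon$, the numbers
$$\kappa_{\circ\beta}=1+\varepsilon c,\qquad\kappa_{i\beta}=1+\varepsilon c+c_i\quad(i\in I)$$
therefore lie in $[1/40,2]$.

### The block

Let $E=Y_\circ\oplus Y$, where $Y_\circ$ is a new line. On $S(E)$ use the chart
$$x^\varepsilon(y)=\big(\sqrt{1-\varepsilon|y|^2},\ \sqrt\varepsilon\,y\big),$$
and put $S^+=S(E)\cap(\mathbb R_{>0}\times Y^+)$.

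Let $F$ be a product of copies of $(S^p)^t$, with one copy $\beta$ for each cell and one for each entry of the enlarged diagonal list. Choose integers $1\le j(i,\beta)\le t$. Define a block with source $E$ by
$$\Phi=\bigoplus_{i\in I\cup\{\circ\}}\ \bigotimes_\beta\Phi_{i\beta},$$
where the factors are as follows.

* If $\beta$ is diagonal, $\Phi_{i\beta}=\phi_{j(i,\beta)}$.
* If $\beta$ is a cell and $Y_i$ is its summand $a,u_0,u_1,u_2$ or $u_3$, then $\Phi_{i\beta}$ is the $t$-fold average of $\Theta,1,\psi_1,\psi_2$ or $\psi_3$, respectively.
* If $\beta$ is a cell not containing $Y_i$, then $\Phi_{i\beta}$ is the $t$-fold average of $\xi$. As a map, this is $\phi_1$.

The splitting of $TF$ is indexed by the $\alpha$ in (4.1), with ranks $n_\alpha=tm_\alpha$. All coefficient forms are positive on $S^+$, because of the summand $Y_\circ$.

Antipodal maps of the individual spheres generate a group of *sign changes* of $F$. It acts freely, and it preserves orientation since $p$ is odd. Let $\Gamma$ be the subgroup of sign changes $\sigma$ with $\Phi\circ\sigma=\Phi$.

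**Proposition 4.1.**

*(a) If $|j(i,\beta)-t\kappa_{i\beta}/4|\le1$ for all $i$ and all diagonal $\beta$, then*
$$W\circ x^\varepsilon=tW_\varepsilon+\mathrm{const}+O(\varepsilon)$$
*in every $C^k$ norm on compact subsets of $Y$, uniformly for large $t$. There is no error term if $j(i,\beta)=t\kappa_{i\beta}/4$.*

*(b) $\Psi$ induces an injective immersion of $S^+\times F/\Gamma$.*

*(c) If $t$ is a large power of $2$, the integers in (a) can be chosen so that $\Gamma$ is trivial.*

*Proof.* (a) For a cell, Lemma 2.2 gives
$$t\langle G_\alpha x^\varepsilon,x^\varepsilon\rangle=1+\varepsilon Q_\alpha(y)=(1+\varepsilon b_\alpha)(1+\varepsilon q^\varepsilon_\alpha).$$
For a diagonal index $\beta$, which we drop from the notation,
$$\langle Gx^\varepsilon,x^\varepsilon\rangle=\frac{j_\circ}t\Big(1+\varepsilon\sum_i\Big(\frac{j_i}{j_\circ}-1\Big)|y_i|^2\Big),\qquad
1+\varepsilon q^\varepsilon=\kappa_\circ\Big(1+\varepsilon\sum_i\Big(\frac{\kappa_i}{\kappa_\circ}-1\Big)|y_i|^2\Big).$$
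Since $j_i/j_\circ=\kappa_i/\kappa_\circ+O(1/t)$, the logarithms differ by a constant plus $O(\varepsilon/t)$. Multiply by $tm_\alpha/2$ and sum.

(b) Split $\Psi$ into components by choosing a summand $i$ and, for each $\beta$, an index in $\mathbb Z/t$. The components with $i=\circ$ are positive multiples of tensor products of sphere variables, and every sphere variable occurs in one of them. So $\Psi(x,\xi)=\Psi(x',\xi')$ implies $\xi'=\sigma\xi$ for a sign change $\sigma$.

Under $\sigma$, each component is multiplied by a sign independent of $(x,\xi)$. Each component is also an injective linear function of $x_i$. So $x_i'=\pm x_i$, with that sign. Since $x,x'\in S^+$, every sign is $+$. Hence $x=x'$ and $\sigma\in\Gamma$.

(c) By the bound on the length of the list, we can assign to the diagonal indices $\beta$ distinct summands $i(\beta)\in I$, none of which is a $u_0$. Choose $j(i,\beta)$ even if $i=i(\beta)$ and odd otherwise.

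Let $\sigma=(\sigma_{\beta,r})\in\Gamma$. Since $\sigma$ fixes $\bigotimes_\beta\Phi_{\circ\beta}$, it multiplies each $\Phi_{\circ\beta}=\phi_j$ by a single sign. So $\sigma_{\beta,r+1}\cdots\sigma_{\beta,r+j}$ is independent of $r$, which gives $\sigma_{\beta,r}=\sigma_{\beta,r+j}$. Here $j$ is odd, hence prime to $t$. So $\sigma_{\beta,r}=\sigma_\beta$ is independent of $r$, and $\prod_\beta\sigma_\beta=1$.

It follows that, for each $i$, the product of the $\sigma_\beta$ over those $\beta$ for which $\Phi_{i\beta}$ is an even map equals $1$. For the summand $u_0$ of a cell, the only such $\beta$ is that cell. So $\sigma_\beta=1$ for all cells. Taking $i=i(\beta)$ then gives $\sigma_\beta=1$ for all diagonal $\beta$. ∎

## 5. Weighted minimal submanifolds near a Morse–Bott minimum

**Proposition 5.1.** *Let $M^m$ be a closed submanifold of a Euclidean space. Let $f$ be a smooth function with $f=0$ and $df=0$ along $M$, whose Hessian $K$ on the normal bundle is positive definite. Then every $C^\infty$ neighbourhood of the zero section contains a normal section whose graph is, for some $\Lambda>0$, a nondegenerate critical point of $\int e^{-\Lambda f}\,d\mathrm{vol}$.*

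The Morse index grows with $\Lambda$, so we must avoid resonant values of $\Lambda$.

*Proof.* Put $\eta=1/\Lambda$. The graph of a normal section $u$ has area element
$$J(u,\nabla u)=\det\big((I-A_u)^2+(\nabla u)^T\nabla u\big)^{1/2},$$
where $A$ is the shape operator of $M$. Write $u=\eta v$. Taylor expansion at $z\in M$ gives
$$\eta^{-1}\big(e^{-f(z+\eta v)/\eta}J(\eta v,\eta\nabla v)-1\big)=-\langle H,v\rangle-\tfrac12\langle Kv,v\rangle+\eta L(z,v,\nabla v,\eta).$$
Here $L$ is smooth up to $\eta=0$, where it equals $\frac12|\nabla v|^2$ plus a function of $(z,v)$. The equation to be solved is therefore
$$\mathcal G_\eta(v):=-H-Kv+\eta\,\mathcal R_\eta(v)=0,$$
where $\mathcal R_\eta$ is the Euler–Lagrange operator of $L$.

Fix an even integer $s>m/2$, as large as we wish. Put $\kappa=(m+s+2)/2$, and fix an integer $\nu>2\kappa$. Constants below may depend on $s$ and $\nu$, but not on $\eta$.

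*Step 1: an approximate solution.* Since $K$ is invertible, we can solve order by order in $\eta$. This gives $v_\eta=\sum_{j<\nu}\eta^jv^{(j)}$, with smooth $v^{(j)}$, such that $\|\mathcal G_\eta(v_\eta)\|_{H^s}\le C\eta^\nu$.

*Step 2: a spectral gap.* The linearization at $v_\eta$ is $\mathcal L_\eta=\eta B_\eta-K$. The operator $B_\eta$ is formally self-adjoint, its coefficients are smooth in $(z,\eta)$, and $B_0$ is $\nabla^*\nabla$ plus a term of order zero. Let $\lambda_1(\eta)\le\lambda_2(\eta)\le\cdots$ be the eigenvalues of $B_\eta\varphi=\lambda K\varphi$.

For some $C_0>0$ and all small $\eta$, the form $\int\langle(B_\eta+C_0K)\varphi,\varphi\rangle$ is uniformly equivalent to $\|\varphi\|_{H^1}^2$. Its $\eta$-derivative is bounded by $C\|\varphi\|^2_{H^1}$. By min–max, the functions $\log(\lambda_j(\eta)+C_0)$ are Lipschitz, uniformly in $j$. Hence, for small $\eta_0$, each function
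$$\chi_j(\eta)=\log\frac{\eta(\lambda_j(\eta)+C_0)}{1+C_0\eta}$$
increases on $[\eta_0,2\eta_0]$ with slope at least $1/(4\eta_0)$.

By Weyl's bound, at most $C\eta_0^{-m/2}$ of the $\chi_j$ take a value in $[-1,1]$ on this interval. For each of them, the set $\{|\chi_j|<b\}$ has length at most $8\eta_0b$. So, for a small constant $c>0$, some $\eta\in[\eta_0,2\eta_0]$ satisfies $|\chi_j(\eta)|\ge c\eta_0^{m/2}$ for all $j$.

Since $e^{\chi_j}-1=(\eta\lambda_j-1)/(1+C_0\eta)$, we obtain $|\eta\lambda_j-1|\ge c'\eta^{m/2}$ for all $j$. Thus, along a sequence $\eta\to0$, the operator $\mathcal L_\eta$ is invertible and
$$\|\varphi\|_{L^2}\le C\eta^{-m/2}\|\mathcal L_\eta\varphi\|_{L^2}.$$
Apply the elliptic estimate $(s+2)/2$ times to $B_\eta\varphi=\eta^{-1}(\mathcal L_\eta\varphi+K\varphi)$. This gives
$$\|\mathcal L_\eta^{-1}\|_{H^s\to H^{s+2}}\le C\eta^{-\kappa}.$$

*Step 3: correction.* Since $s>m/2$, the maps $\mathcal G_\eta:H^{s+2}\to H^s$ have uniformly bounded second derivatives on the unit ball about $v_\eta$. Consider
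$$\varphi\mapsto\varphi-\mathcal L_\eta^{-1}\mathcal G_\eta(v_\eta+\varphi)$$
on a ball of radius $C_1\eta^{\nu-\kappa}$ in $H^{s+2}$. It moves the origin by at most $C\eta^{\nu-\kappa}$, and its Lipschitz constant is $O(\eta^{\nu-2\kappa})$. For $C_1=2C$ and small $\eta$ in our sequence, it has a fixed point $\varphi$.

The linearization at $v_\eta+\varphi$ differs from $\mathcal L_\eta$ by $O(\eta^{\nu-\kappa})$, so it is invertible. The solution is smooth by elliptic regularity. Finally, $u=\eta(v_\eta+\varphi)$ tends to $0$ in $H^{s+2}$, and $s$ was arbitrarily large. ∎

## 6. A calibration

The next lemma is a form of Lawlor's criterion that also applies to submanifolds that are not cones. Here $|A_\nu|$ is the Hilbert–Schmidt norm of the shape operator.

**Lemma 6.1.** *Let $n\ge8$. Let $\Sigma^n$ be an oriented minimal submanifold, properly embedded in $B_R\setminus\{0\}$ and transverse to the spheres $\partial B_r$, with $\mathcal H^{n-1}(\Sigma\cap\partial B_r)\to0$ as $r\to0$. Suppose that*

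*(i) $|A_\nu|\le n|\nu|/(16|x|)$ for every normal vector $\nu$ at every $x\in\Sigma$;*

*(ii) the normal map $(x,\nu)\mapsto x+\nu$ is injective on $\{|\nu|\le4|x|/n\}$.*

*Then $\Sigma\cap B_r$ is area-minimizing for $r<R/2$.*

*Proof.* Put $\sigma=n|\nu|/(4|x|)$. On the tube $\{\sigma\le1\}$ we have $|A_\nu|\le\sigma/4$ and $|x|/2\le|x+\nu|\le3|x|/2$. So the normal map embeds the tube, properly over $B_{R/2}\setminus\{0\}$. Let $\pi(x+\nu)=x$. Its differential is the orthogonal projection to $T_x\Sigma$ followed by $(I-A_\nu)^{-1}$.

Let $x^T$ be the tangential part of $x$. By minimality, $d(\iota_{x^T}\mathrm{vol}_\Sigma)=n\,\mathrm{vol}_\Sigma$. Define
$$\omega=\tfrac1n(1-\sigma^2)\,\pi^*(\iota_{x^T}\mathrm{vol}_\Sigma)$$
on the tube, and $\omega=0$ elsewhere. This form is continuous on $B_{R/2}$ and locally Lipschitz away from $0$. In the tube,
$$d\omega=\Big(1-\sigma^2+\frac{2\sigma^2|x^T|^2}{n|x|^2}\Big)\pi^*\mathrm{vol}_\Sigma-\frac{\sigma}{2|x|}\,d|\nu|\wedge\pi^*(\iota_{x^T}\mathrm{vol}_\Sigma).$$
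The two terms are orthogonal, since $d|\nu|$ is a unit normal covector. Moreover,
$$|\pi^*\mathrm{vol}_\Sigma|=\frac1{\det(I-A_\nu)},\qquad|\pi^*(\iota_{x^T}\mathrm{vol}_\Sigma)|=\frac{|(I-A_\nu)x^T|}{\det(I-A_\nu)} .$$
We have $\operatorname{tr}A_\nu=0$, and $\log(1-s)\ge-s-s^2$ for $|s|\le1/2$. So $\det(I-A_\nu)^2\ge e^{-2|A_\nu|^2}\ge1-\sigma^2/8$. Hence
$$|d\omega|^2\le\frac{(1-\frac34\sigma^2)^2+\frac{25}{64}\sigma^2}{1-\sigma^2/8}\le1 .$$
Since $\omega$ is bounded, its distributional differential has no extra term at $0$. So the mollifications $\omega_\epsilon$ also satisfy $|d\omega_\epsilon|\le1$.

Let $T$ be a competitor. After projecting, we may assume it is supported in $\overline B_r$. Then
$$\mathbf M(T)\ge\lim_{\epsilon\to0} T(d\omega_\epsilon)=\int_{\Sigma\cap\partial B_r}\omega=\mathcal H^n(\Sigma\cap B_r),$$
where the last equality is Stokes' theorem on $\Sigma$. ∎

The *minimal product* of minimal submanifolds $L_i$ of unit spheres is $\prod\lambda_iL_i$, where $\lambda_i^2=\dim L_i/\sum_j\dim L_j$. It is again minimal in a unit sphere. The next lemma is essentially Zhang's theorem [Z1].

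**Lemma 6.2.** *Fix finitely many closed embedded minimal submanifolds $L_i$ of spheres, each of positive dimension. Let $L^{n-1}$ be a minimal product of copies of them. If $n$ is large, then $C(L)$ satisfies (ii), and it satisfies (i) with $32$ in place of $16$.*

*Proof.* By compactness there is a constant $C$ such that
$$|A_\nu|\le C|\nu|,\qquad|\langle y-x,\nu\rangle|\le\tfrac C2|\nu|\,|y-x|^2$$
for all $x,y\in L_i$ and all Euclidean normals $\nu$ at $x$. Since $\lambda_i\ge n^{-1/2}$, both inequalities hold for $L$ with $C\sqrt n$ in place of $C$. The first gives (i) for large $n$.

Now let $\nu$ be normal to the cone at $x\in L$, with $|\nu|<1/(C\sqrt n)$. For $y\in L\setminus\{x\}$,
$$\langle y,x+\nu\rangle=1-\tfrac12|y-x|^2+\langle y-x,\nu\rangle<1=\langle x,x+\nu\rangle .$$
So the point $r(x+\nu)$ determines $x$ as the unique maximum point of a linear function on $L$, and it determines $r$ as the maximum value. This gives (ii) once $4/n<1/(C\sqrt n)$. ∎

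## 7. Proof of Theorem A

Take the system and the embedding $M\subset Y^+$ from Proposition 3.1. With the notation of §4, put
$$f=\tfrac14\sum m_\alpha(q^0_\alpha)^2 .$$
Every equation of the system occurs here with positive multiplicity. (For $p=3$, this is the purpose of the second copy of $Q_0-b_0$.) The eight appended functions are linear combinations of the others. So $f$ satisfies the hypotheses of Proposition 5.1.

Fix $\Lambda$ and a nondegenerate critical point $M'\subset Y^+$ of $\int e^{-\Lambda f}d\mathrm{vol}$, given by that proposition, so close to $M$ that its metric lies in the interior of $\mathcal U$.

Let $t\to\infty$ through powers of $2$, put $\varepsilon=\sqrt{\Lambda/t}$, and take the blocks of Proposition 4.1(c). Since $\mu=0$, we have $\gamma=0$. By (4.1) and Proposition 4.1(a),
$$W\circ x^\varepsilon-\mathrm{const}\longrightarrow-\Lambda f,\qquad\varepsilon^{-1}(x^\varepsilon)^*g_{S(E)}\longrightarrow|dy|^2,$$
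smoothly on compact subsets of $Y$.

Since $M'$ is nondegenerate, the implicit function theorem gives submanifolds $M_t$, converging smoothly to $M'$, such that $x^\varepsilon(M_t)\subset S^+$ is $W$-minimal in $S(E)$. Fix a large $t$. By Lemma 2.1 and Proposition 4.1(b, c), $\Psi$ is a minimal embedding of
$$x^\varepsilon(M_t)\times F\cong M\times(S^p)^{\ell_0}$$
into a unit sphere, for some $\ell_0$. Property 1 follows from (2.2).

Finally, take the minimal product with $\ell-\ell_0$ round copies of $S^p$. This preserves embeddedness and property 1. If $M$ is orientable and $\ell$ is large, the cone is area-minimizing by Lemmas 6.1 and 6.2. ∎

## 8. Proof of Theorem B

### Step 1: a degenerate critical point

Repeat the construction in the proof of Proposition 3.1 with a single variable $z$ and with no $P_i$ or $U_j$. Choose $N\ge8$ and polynomials $\lambda_c$ with $\lambda_N=z^k$, using only rational coefficients. Fix a small rational $\delta>0$, then a small rational $\varepsilon>0$. Let $\mu>0$ be a small rational, to be fixed below. Then $\gamma>0$ and $\gamma=O(\mu)$.

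Let $y^*\in Y^+$ be the solution of the system with $z=0$. Let $\zeta\in\mathbb R^{6N}$ record, for each cell, the four functions $Q_j-b_j$ and the two functions from (3.2). By the triangular structure, $z=(s^2-1)/\delta$ and $\zeta$ are analytic coordinates centred at $y^*$. They depend smoothly on $\mu$, and
$$w_N=\delta z^k+O(|\zeta|).$$

Each $q^\varepsilon_\alpha$ is linear in $\zeta$, except that the eight appended functions also contain the term $\gamma w_N^2/(8p)$. By (4.1), $W_\varepsilon$ is an analytic function of $(\zeta,w_N)$ of the form
$$W_\varepsilon=-\mathcal Q(\zeta)+\tfrac12\varepsilon\gamma\,w_N^2+O\big(|(\zeta,w_N)|^3\big).$$
The quadratic form $\mathcal Q$ is positive definite, uniformly for small $\mu$.

Fix $\mu$ so small that $\partial_\zeta^2W_\varepsilon(y^*)<0$ in the coordinates $(z,\zeta)$. In these coordinates,
$$W_\varepsilon(z,0)=\tfrac12\varepsilon\gamma\delta^2z^{2k}+O(z^{3k}),\qquad\partial_\zeta W_\varepsilon(z,0)=O(z^k).$$
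So the local maxima in $\zeta$ form an analytic curve $\mathcal C=\{\zeta=\zeta(z)\}$, with $\zeta(z)=O(z^k)$. Along $\mathcal C$, the function $W_\varepsilon$ is $O(z^{2k})$ and is at least $W_\varepsilon(z,0)$. Hence, along $\mathcal C$,
$$W_\varepsilon=cz^{2k}+O(z^{2k+1})\ \text{ with }c>0,\qquad dW_\varepsilon=O(z^{2k-1}). \tag{8.1}$$
The Hessian at $y^*$ is negative semidefinite, with kernel $T\mathcal C$.

### Step 2: the cone

All the numbers $\kappa_{i\beta}$ are rational. Choose $t$ so that every $j(i,\beta)=t\kappa_{i\beta}/4$ is an integer. By Proposition 4.1(a), $W\circ x^\varepsilon=tW_\varepsilon+\text{const}$ exactly. So $x^*=x^\varepsilon(y^*)$ is a critical point of $W$ on $S(E)$, and
$$L_1=\Psi(\{x^*\}\times F)\cong F/\Gamma$$
is an embedded orientable minimal submanifold of a sphere.

Replace $\Phi$ by its $\ell$-fold average, keeping the names $W$ and $\Psi$. Up to an additive constant, this multiplies $W$ by $\ell$. Now $\Psi$ is an injective immersion of $S^+\times F'$, where $F'=(F/\Gamma)^\ell$. The submanifold $L=\Psi(\{x^*\}\times F')$ is the minimal product of $\ell$ copies of $L_1$. Put $n=\dim L+1$, and fix $\ell$ so large that $n\ge8$ and Lemma 6.2 applies.

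### Step 3: a slow solution

The weight $e^W$ is homogeneous of degree $n-1$. For $\theta(\tau)\in S(E)$, the curve $e^{-\tau}\theta(\tau)$ has weighted length $\int e^{-n\tau+W(\theta)}\sqrt{1+|\dot\theta|^2}\,d\tau$. It is $W$-minimal in $E$ exactly when
$$\nabla_\tau\dot\theta=(1+|\dot\theta|^2)\big(n\dot\theta+\nabla^{S(E)}W(\theta)\big). \tag{8.2}$$

From now on, let $(z,\zeta)$ be Fermi coordinates about $x^\varepsilon(\mathcal C)$, centred at $x^*$. Then (8.1) holds for $W-W(x^*)$, with a new $c>0$. Linearized at the equilibrium $x^*$, equation (8.2) reads
$$\ddot z=n\dot z,\qquad\ddot\zeta=n\dot\zeta+\partial_\zeta^2W(x^*)\,\zeta .$$
The associated first-order system has a simple eigenvalue $0$, and its other eigenvalues have positive real part.

Put $\omega=(\zeta,\dot z,\dot\zeta)$. By the centre manifold theorem [Ca], there is a locally invariant $C^2$ curve $\omega=h(z)$ with $h(0)=h'(0)=0$. By (8.1), equation (8.2) has the form
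$$\dot\omega=\mathsf M\omega+\big(0,\ 2kc\,z^{2k-1}+O(z^{2k}),\ O(z^{2k-1})\big)+O\big((|z|+|\omega|)|\omega|\big),$$
where $\mathsf M$ is invertible and the middle component of $\mathsf M\omega$ is $n\dot z$.

On the invariant curve, $\dot\omega=h'(z)\dot z=O(|z||h|)$. Invertibility of $\mathsf M$ gives $h=O(z^{2k-1})$. The middle component then gives
$$\dot z=-\frac{2kc}{n}z^{2k-1}+O(z^{2k}).$$
A solution with small $z(0)>0$ exists for all $\tau\ge0$ and satisfies $z\asymp\tau^{-1/(2k-2)}$ as $\tau\to\infty$. We obtain a solution of (8.2) in $S^+$ with
$$|\theta(\tau)-x^*|\asymp\tau^{-1/(2k-2)}. \tag{8.3}$$
Its first derivative tends to zero, and by (8.2) so do all higher derivatives.

### Step 4: minimization

Let
$$\Sigma=\{e^{-\tau}\Psi(\theta(\tau),\xi):\tau>0,\ \xi\in F'\}.$$
By Lemma 2.1, this is an oriented minimal submanifold, properly embedded in $B_1\setminus\{0\}$. As $r\to0$, the rescalings $r^{-1}\Sigma$ converge to $C(L)$ smoothly away from $0$, with multiplicity one. So condition (i) of Lemma 6.1 holds near $0$.

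Condition (ii) also holds near $0$. Otherwise there would be pairs of distinct points of the normal tube, tending to $0$, with equal images. The norms of their base points are within a factor $3$ of each other. After rescaling and passing to a subsequence, both points converge to the same point of the tube of $C(L)$, by (ii) for the cone. But the normal map of $C(L)$ is a local diffeomorphism there, and the rescaled normal maps converge to it in $C^1$. This is a contradiction.

By Lemma 6.1, $\Sigma$ is area-minimizing in a small ball. Finally, $\Psi$ is bi-Lipschitz near the compact set $\{x^*\}\times F'$. Therefore
$$\operatorname{dist}_{\mathcal H}\big(r^{-1}(\Sigma\cap\partial B_r),L\big)\asymp|\theta(-\log r)-x^*|,$$
and (8.3) completes the proof. ∎
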